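\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\A}{\mathcal{A}}

\begin{document}
\title{Density of Johnson subgroups within the images of quantum representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the closure of the quantum image of every Johnson subgroup of the
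mapping class group, in every genus $g\geq 2$ and at every $SU(2)$ or $SO(3)$
level outside a short explicit list. Its identity component is the product of
the special unitary groups of the known summands. This was previously known at
prime levels only. A conjecture of Andersen and Fjelstad follows.
\end{abstract}

\section{Introduction and statements}

We study how large the image of the mapping class group $M_g$ of a closed
oriented surface $\Sigma_g$ is under the quantum representations $\rho_p$.
Funar \cite{F} and Masbaum \cite{Ma} showed that it is almost always infinite.
Funar and Kohno \cite{FK} proved that the image of each Johnson subgroup
contains a free non-abelian group if $g\geq3$ and
$p\notin\{3,4,8,12,16,24\}$, and also for $g=2$ if moreover $p$ is even and
$p\neq 40$.

Much more is known at prime levels. Roberts \cite{Ro} proved irreducibility,
Larsen and Wang \cite{LW} proved that the $SO(3)$ image is dense in the
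projective unitary group, and Detcherry, Godfard and Santharoubane \cite{DGS}
recently extended density to punctured surfaces. At composite levels the
eigenvalues of a Dehn twist no longer separate the colors, and to our knowledge
even the irreducible summands were known only in special cases. Korinman
\cite{Ko} found them in genus two for some levels with two prime factors, and
Koberda and Santharoubane \cite{KS} proved irreducibility in the presence of a
puncture colored $1$. Andersen and Fjelstad \cite{AF} split the $SU(2)$
representation of even level into two summands, and conjectured that both are
irreducible when $g\geq2$ and the level is large.

We index the representations as in \cite{FK}.

\begin{definition}
Let $p\geq3$ and $p\not\equiv2\pmod 4$. For odd $p$, put $r=p$ and let $\rho_p$
be the projective representation of $M_g$ given by the $SO(3)$ theory
$\mathcal V_p$ of \cite{BHMV}, with $A$ a primitive $2p$-th root of unity. For
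$4\mid p$, put $r=p/4$ and use the $SU(2)$ theory $\mathcal V_{p/2}$, with $A$ a
primitive $p$-th root of unity. We write $V$ for the underlying complex vector
space.
\end{definition}

Some structure on $V$ is known from \cite{BHMV}, and we use it to define spaces
$V_\sigma$.
\begin{itemize}
\item If $p$ is odd, there is a single space $V_\sigma=V$.
\item If $p\equiv4\pmod8$, then $V=V_\sigma\otimes V''$, where $V_\sigma$ is the
space of $\rho_{p/4}$ and $M_g$ acts on $V''$ through a finite group.
\item If $8\mid p$, then $V=\bigoplus_\sigma V_\sigma$, where $\sigma$ runs over
$H^1(\Sigma_g;\Z/2)$ if $p\equiv8\pmod{16}$ and over the spin structures if
$16\mid p$. The group $M_g$ permutes these summands.
\end{itemize}
Let $\mathbb G_p\subset PGL(V)$ be the image of $\prod_\sigma SL(V_\sigma)$.
The Johnson subgroup $I_g(k)$ is the kernel of the outer action of $M_g$ on
$\pi_1\Sigma_g$ modulo the $(k+1)$-st term of its lower central series. Thus
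$I_g(0)=M_g$ and $I_g(1)$ is the Torelli group.

\begin{theorem}\label{main}
Let $g\geq2$, $p\geq5$ and
$p\notin\{8,12,16,24,32,40,48,72,120\}$. For every $k\geq0$, the identity
component of the Zariski closure of $\rho_p(I_g(k))$ is $\mathbb G_p$.
\end{theorem}

When $A$ is chosen so that $\rho_p$ is unitary, this says that the identity
component of the topological closure is the image of
$\prod_\sigma SU(V_\sigma)$. In particular, for \emph{every} odd $p\geq5$, each
Johnson subgroup has dense image in $PU(V)$.

\begin{corollary}\label{free}
For $g\geq2$ and $p\notin\{3,4,8,12,16,24\}$, every group $\rho_p(I_g(k))$
contains a free non-abelian group. For $p$ as in Theorem \ref{main}, it contains
a free group of rank two which is Zariski dense in $\mathbb G_p$.
\end{corollary}

\begin{corollary}\label{irr}
Let $g$ and $p$ be as in Theorem \ref{main}. If $p$ is odd, $\rho_p$ is
irreducible. If $8\mid p$, it is the sum of exactly two irreducible
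representations. Hence the conjecture of Andersen and Fjelstad holds at all even
levels $r-2\geq12$ other than $16$ and $28$.
\end{corollary}

\begin{remark}
The values $p\leq24$ in the list are already excluded in \cite{FK}. For
$p=48,72,120$ the conclusion of Theorem \ref{main} is false, since the modular
invariants $E_6,E_7,E_8$ give a third invariant summand
\cite[Theorem 2]{AF}. We expect it to fail for $p=32$ and $p=40$ too, because of
coincidences among small modular categories, but we do not prove this. The
closure for these five values of $p$ is not determined here.
\end{remark}

The proof starts on a one-holed torus with boundary color $2$. For a suitable
Galois conjugate, a piece $\W$ of this block has signature $(N-1,1)$, and we show
that $B_3$ acts on it with Zariski dense image. The other blocks are mostly too
small to carry a representation of $\fsl(\W)$. So the Lie algebra of the closure
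contains $\fsl(\W)\otimes1$, acting by zero elsewhere. We deduce that it has an
ideal $\fsl(U)$ for some $U\subset V_\sigma$. Then we enlarge $U$ using curves of
small color, around which twist eigenvalues cannot collide.

Several tools are borrowed. The integrals in Section \ref{torus} are variants of
those of Felder \cite{Fe} and Felder--Stevens--Varchenko \cite{FSV}. Lemma
\ref{assoc} is a simple case of the theory of plain representations \cite{BZ}.
Lowering the largest color by a flip is an idea of Bonahon and Wong \cite{BW},
who used it for the skein algebra. Recovering curve operators from a puncture of
small color is in the spirit of \cite{KS}, and building large unitary groups from
small ones goes back to \cite{FLW}. We also use the Galois symmetry of
\cite{CoG} and Putman's connectivity trick \cite{Pu}.

\section{Representations of $B_3$ and complex hyperbolic groups}\label{torus}

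\subsection{Conventions}
The case $p\equiv4\pmod8$ reduces to that of $p/4$. So from now on odd $r$ refers
to the $SO(3)$ theory and even $r$ to the $SU(2)$ theory. Put $d=r$ for odd $r$
and $d=r/2$ for even $r$. Put $q=A^2$ and $[n]=(q^n-q^{-n})/(q-q^{-1})$.

Up to scalars all our operators are defined over $\mathbb Q(A)$, so statements
about Zariski closures do not depend on the choice of $A$. The invariant
Hermitian form is positive definite for $q=(-1)^re^{\pi i/r}$, and we make this
choice unless we say otherwise. In particular all the Lie algebras of Zariski
closures below are reductive and stable under adjoints.

We recall some standard facts \cite{BHMV,MV,MP}. A \emph{handle} is an embedded
one-holed torus, and curves are simple and closed.

\medskip\noindent
\textbf{(F1)} The colors are $0,\dots,r-2$. A triple is admissible if it
satisfies the triangle inequalities and its sum is even and at most $2r-4$.
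Admissible colorings of a pants decomposition index an orthogonal basis of $V$.
For odd $r$ only even colors index the basis, but a color $a$ may be traded for
$r-2-a$; in this sense we will use the color $1$. We write $\Pi_a(x)$ for the
projector onto color $a$ on a curve $x$, and $Z_c(x)$ for the operator of $x$
colored $c$. Thus $Z_2=Z_1^2-1$. On color $a$ we have
$Z_1(x)=-q^{a+1}-q^{-a-1}$, and the Dehn twist $T_x$ acts by
$\mu_a=(-1)^aA^{a(a+2)}$. Note that
\begin{equation}\label{mu}
\mu_{a+2}/\mu_a=q^{2(a+2)},\qquad \mu_{2t}=q^{2t(t+1)}.
\end{equation}

\noindent
\textbf{(F2)} If $x,y$ are curves meeting twice in a four-holed sphere with
colored boundary, then $Z_1(x)$ is tridiagonal in the basis given by $y$, and its
entries next to the diagonal are nonzero. Hence every eigenvector of $Z_1(x)$ has
a nonzero coordinate on the smallest admissible color of $y$.

\medskip\noindent
\textbf{(F3)} Let $S$ be a handle and $\alpha,\alpha'\subset S$ curves meeting
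once. The block $V(S;2t)$ has an orthogonal basis $e_n$, $t<n<r-t$ (with $n$ odd
if $r$ is odd), where $\alpha$ has color $n-1$. Put $X=Z_1(\alpha)$ and
$Y=Z_1(\alpha')$. Up to a common factor in the norms,
\begin{equation}\label{norm}
\langle e_n,e_n\rangle=\prod_{i=1}^t\frac{[n+i]}{[n-i]},\qquad
Ye_n=e_{n+1}+\frac{[n+t][n-1-t]}{[n][n-1]}\,e_{n-1}.
\end{equation}

\noindent
\textbf{(F4)} For even $r$ the operators $J_x=Z_{r-2}(x)$ commute, and the
$V_\sigma$ are their joint eigenspaces. On $V_\sigma$ the colors of $x$ have
parity $\sigma(x)$, where $\sigma:H_1(\Sigma_g;\Z/2)\to\Z/2$ is linear for odd
$d$ and is a quadratic refinement of the intersection form for even $d$. The
operator $J_x$ replaces $a$ by $r-2-a$ on a curve meeting $x$ once.

\medskip\noindent
\textbf{(F5)} The action on $V(S;0)$ is a Weil representation with finite image.
If $u$ is prime to $2r$, a matrix congruent to $\mathrm{diag}(u^{\pm1},u^{\mp1})$
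modulo $8r$ maps $e_u$ to a multiple of $e_1$ \cite{Je,CoG}.

\begin{definition}
A handle $S$ is \emph{good} for $\sigma$ if $r$ is odd, or if $r$ is even and
$\sigma(x)\equiv d+1\pmod 2$ for all nonseparating $x\subset S$.
\end{definition}

For $g\geq2$ every $\sigma$ has a good handle. For odd $r$ put $\W_t=V(S;2t)$,
which has dimension $(r-1)/2-t$. For even $r$ the block $V(S;2t)$ splits into
four \emph{pieces} according to $\sigma|_S$, and $\W_t$ denotes the good one. The
pieces are distinguished by the parity of $n$ and by the sign of $J_{\alpha'}$,
which exchanges the lines of $e_n$ and $e_{r-n}$. The three other pieces are
permuted by the mapping class group $B_3$ of $S$. So they have the same
dimension, namely half the number of indices $n\not\equiv d\pmod2$. It follows
that $\W_t$ has an orthogonal basis indexed by
\begin{equation}\label{piece}
n\equiv d\!\!\pmod 2,\quad t<n\leq d,\quad
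\text{where $n=d$ occurs only if $t\not\equiv d\!\!\pmod 2$.}
\end{equation}
Put $\W=\W_1$ and $N=\dim\W$. In all cases $\W$ is indexed by $n=3,5,\dots,d-2$
for odd $d$, and by $n=2,4,\dots,d$ for even $d$.

\subsection{The image of $B_3$}

\begin{proposition}\label{dense}
If $d\geq8$, then $T_\alpha$ and $T_{\alpha'}$ generate a Zariski dense subgroup
of $PGL(\W)$.
\end{proposition}

\begin{proof}
Let $\epsilon=1$ for odd $r$ and $\epsilon=i$ for even $r$, and put
\[
(\beta,\kappa,\Xi)=\Big(\tfrac2d,\,1,\,\tfrac1d(1+2\Z)\Big)\ \text{ for odd }d,
\qquad
(\beta,\kappa,\Xi)=\Big(\tfrac1r,\,\tfrac12,\,\tfrac1d\Z\Big)\ \text{ for even }d.
\]
In this proof we use the Galois conjugate $q=\epsilon e^{\pi i\beta}$. Put
$\xi_n=\beta n-\kappa$. As $n$ runs over the indices of $\W$, the number
$|\xi_n|$ takes once each of the values
\begin{equation}\label{xis}
\tfrac1d,\tfrac3d,\dots,\tfrac{d-4}d\quad(d\text{ odd}),\qquad
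0,\tfrac1d,\dots,\tfrac12-\tfrac1d\quad(d\text{ even}).
\end{equation}

\smallskip\noindent\emph{Step 1: a model for $\W$.}
On $\W$ we have $\epsilon^2(X^2-2)=2\cos2\pi\xi_n$. By \eqref{norm}, the norm of
the $n$-th basis vector has the sign of $\cos2\pi\beta-\cos2\pi\xi_n$, up to a
global sign. So $\W$ has signature $(N-1,1)$, and the negative basis vector is
the one with the smallest $|\xi_n|$.

For $\xi\in\Xi$ the number $e^{\pi i\xi^2/2\beta}$ depends only on
$\cos2\pi\xi$. Choose a polynomial $\phi$ with
$\phi(2\cos2\pi\xi)=e^{\pi i\xi^2/2\beta}$ on $\Xi$. Comparing consecutive ratios
with \eqref{mu} gives the first of the following equalities on $\W$, up to a
scalar of modulus one. The second follows by conjugation.
\begin{equation}\label{twists}
T_\alpha=\phi\big(\epsilon^2(X^2-2)\big),\qquad
T_{\alpha'}=\phi\big(\epsilon^2(Y^2-2)\big).
\end{equation}

Consider odd, $2r$-periodic sequences $(F_n)_{n\in\Z}$ which vanish for
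$n\equiv0,\pm1\pmod r$. After rescaling the $e_n$, formula \eqref{norm} for $t=1$
becomes
\[
(YF)_n=\frac{[n-1]F_{n+1}+[n+1]F_{n-1}}{[n]}.
\]
The reflection $n\mapsto r-n$ commutes with $Y$, and for even $r$ it equals
$\pm J_{\alpha'}$. So $\W$ consists of the sequences supported on
$n\equiv d\pmod2$ which satisfy $F_{2d-n}=(-1)^dF_n$.

Put $(DF)_n=(F_{n+1}-F_{n-1})/[n]$, and $(DF)_n=0$ if $r\mid n$. The map $D$ is
injective on $\W$. The identity $[n+2][n-1]-[n-2][n+1]=[n]([n+1]-[n-1])$ gives
\begin{equation}\label{DY}
(DYF)_n=(DF)_{n+1}+(DF)_{n-1}.
\end{equation}

\smallskip\noindent\emph{Step 2: two integrals.}
Let $E(z,\tau)=\theta_1(z,\tau)/\theta_1'(0,\tau)$, where $\theta_1$ is the odd
theta function of the lattice $\Z+\tau\Z$. On the parallelogram with vertices
$0,1,1+\tau,\tau$, take the branch of $\log E$ asymptotic to $\log z$ at $0$. On
the edges,
\begin{gather*}
\log E(z+1)=\log E(z)-\pi i,\qquad
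\log E(z+\tau)=\log E(z)+\pi i-\pi i\tau-2\pi iz,\\
\log E(z/\tau,-1/\tau)=\log E(z,\tau)-\log\tau+\pi iz^2/\tau .
\end{gather*}
For real $\xi$ put
$f_\xi(z)=E(z,\tau)^{-2\beta}e^{\pi i\tau\xi^2/2\beta+2\pi i\xi z}$ and
\[
\Phi(\xi;\tau)=e^{-\pi i\xi}\int_0^1f_\xi\,dz,\qquad
\Psi(\xi;\tau)=\int_0^\tau f_{\xi-\beta}\,dz .
\]
These integrals converge because $2\beta<1$. They are holomorphic in $\tau$ and
Schwartz in $\xi$, and $\Phi$ is even in $\xi$ because $E(1-z)=E(z)$. We have
$f_\xi(z+1)=e^{2\pi i(\xi+\beta)}f_\xi(z)$ and
$f_\xi(z+\tau)=e^{-2\pi i\beta}f_{\xi+2\beta}(z)$. Cauchy's theorem on the
parallelogram therefore gives
\begin{equation}\label{cauchy}
\Phi(\xi+\beta)-\Phi(\xi-\beta)=2ie^{\pi i\beta}\sin(\pi\xi)\,\Psi(\xi).
\end{equation}
In particular $\Psi$ is even. Substituting $z/\tau$ for $z$ gives
\[
e^{\pi i\xi}\,\Phi(\xi;-1/\tau)=\tau^{2\beta-1}\int_0^\tau E(z,\tau)^{-2\beta}
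e^{-\pi i(\xi-2\beta z)^2/2\beta\tau}\,dz .
\]
Write the last Gaussian as a Fourier transform. With $w=2\beta-\frac12<0$ and a
constant $C\neq0$, we obtain
\begin{equation}\label{modular}
\Phi(\xi;-1/\tau)=C\tau^w\!\int_{\mathbb R}\!\Psi(y;\tau)e^{-\pi i\xi y/\beta}dy,
\qquad
\Phi(\xi;\tau+1)=e^{\pi i\xi^2/2\beta}\Phi(\xi;\tau),
\end{equation}
where the second formula is immediate from the definition.

\smallskip\noindent\emph{Step 3: a modular form with values in $\W$.}
Define
\begin{align*}
F_n(\tau)&=\sum_{m\in\Z}(-1)^m\,\Phi(\xi_n+2\kappa m;\tau)
&&\text{for }n\equiv d\!\!\pmod2,\\
H_n(\tau)&=\sum_{m\in\Z}(-1)^{dm}\,\Psi(\xi_n+2\kappa m;\tau)
&&\text{for }n\not\equiv d\!\!\pmod2,
\end{align*}
and let both vanish for the other parity. Then $F_{-n}=-F_n$ and
$F_{2d-n}=(-1)^dF_n$. Summing \eqref{cauchy} gives
$F_{n+1}-F_{n-1}=2ie^{\pi i\beta}\sin(\pi\xi_n)H_n$. For odd $d$ the case $n=0$
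shows that $F_1=0$. Thus $F(\tau)\in\W$.

For $n\not\equiv d$ the number $[n]$ is a constant multiple of
$\epsilon^n\sin\pi\xi_n$. If $[n]=0$ then $d$ is odd, and $H_n=0$ because $\Psi$
is even. Hence $H_n$ is a constant multiple of $\epsilon^n(DF)_n$. By
\eqref{DY}, the injective linear map taking $F$ to $H$ intertwines
$\epsilon^2(Y^2-2)$ with the operator $(\Lambda H)_n=H_{n+2}+H_{n-2}$.

Poisson summation and \eqref{modular} give
\[
H_n(\tau)=\tau^{-w}\sum_{\xi\in\Xi}c_\xi\,\Phi(\xi;-1/\tau)\,e^{\pi i\xi n},
\]
with constants $c_\xi$ of equal modulus. Replacing $\tau$ by $\tau/(1-\tau)$ adds
$1$ to $-1/\tau$. This multiplies the term of index $\xi$ by
$\phi(2\cos2\pi\xi)$, and $2\cos2\pi\xi$ is the eigenvalue of $\Lambda$ on that
term. By \eqref{twists}, up to scalars of modulus one,
\begin{equation}\label{equiv}
F(\tau+1)=T_\alpha F(\tau),\qquad
F\big(\tau/(1-\tau)\big)=(1-\tau)^w\,T_{\alpha'}F(\tau).
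\end{equation}

As $\operatorname{Im}\tau\to\infty$, the function $E$ tends to $\sin(\pi z)/\pi$,
and the term $m=0$ dominates in $F_n$. The beta integral shows that $F_n$ is
asymptotic to a nonzero constant times
\[
\frac{e^{\pi i\tau\xi_n^2/2\beta}}{\Gamma(1-\beta+\xi_n)\,\Gamma(1-\beta-\xi_n)} .
\]
By \eqref{xis} these leading terms are nonzero and bounded, and their rates of
decay are distinct. So the vectors $F(\tau)$ span $\W$.

\smallskip\noindent\emph{Step 4: irreducibility.}
Suppose that $\W$ has a proper nonzero invariant subspace. If it is
nondegenerate, then it or its orthogonal complement is definite. Otherwise its
radical is an invariant line $\ell$, and the twists act on $\W/\ell^\perp$ by
roots of unity. In both cases there is an equivariant surjection $\pi$ from $\W$
onto a nonzero unitary representation.

By \eqref{equiv} the function $\|\pi F(\tau)\|^2(\operatorname{Im}\tau)^w$ is
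$SL(2,\Z)$-invariant. Since $w<0$, it tends to $0$ at the cusp and its logarithm
is subharmonic. By the maximum principle it vanishes identically. This
contradicts the fact that the $F(\tau)$ span $\W$.

\smallskip\noindent\emph{Step 5: density.}
A subgroup of $PU(N-1,1)$ which fixes no boundary point and preserves no proper
totally geodesic submanifold of complex hyperbolic space is Zariski dense, and
these submanifolds are complex or totally real subspaces \cite{CG}. So an
irreducible subgroup of $U(N-1,1)$ is Zariski dense in $PGL(N,\C)$, unless it is
conjugate into $U(1)\cdot O(N-1,1)$. In the latter case the trace of $T_\alpha$,
divided by its eigenvalue on the negative basis vector, is real. We compute this
quotient from \eqref{xis}.

For even $d$ it equals
\[
\sum_{0\leq\nu<d/2}e^{\pi i\nu^2/d}
=\tfrac12\big(\sqrt d\,e^{\pi i/4}+1-e^{\pi id/4}\big),
\]
which is not real. For odd $d$ put $\theta=2\pi/d$ and $\zeta=e^{i\theta}$. The
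quotient is Galois conjugate to
\[
\sum_{l=1,3,\dots,d-4}\zeta^{l^2-1}
=\zeta^{-1}\Big(\frac{\mathcal G-1}2-\zeta^4\Big),
\]
where the Gauss sum $\mathcal G$ is $\sqrt d$ for $d\equiv1$ and $i\sqrt d$ for
$d\equiv3\pmod4$. The imaginary part is
$-\frac12(\sqrt d-1)\sin\theta-\sin3\theta<0$ in the first case, as $d\geq9$. It
is $\frac12(\sqrt d\cos\theta+\sin\theta)-\sin3\theta>0$ in the second, as
$d\geq11$.
\end{proof}

\subsection{Separating $\W$ from the other blocks}
Let $\g_S$ be the Lie algebra of the Zariski closure of
$\langle T_\alpha,T_{\alpha'}\rangle$ acting on $\bigoplus_tV(S;2t)$. By
Proposition \ref{dense}, exactly one simple ideal $\s$ of $\g_S$ acts
nontrivially on $\W$, and it acts there as $\fsl(\W)$.

\begin{proposition}\label{separate}
Let $d\geq8$ and $r\neq18$. Then $\s$ acts by zero on $\W_t$ for every $t\neq1$.
If $4\mid r$, it also acts by zero on all the pieces which are not good.
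\end{proposition}

\begin{proof}
The block $t=0$ has finite image, and $\s$ acts by zero on any module of
dimension less than $N$. This settles the cases where $r$ is odd or $4\mid r$.

Let $r=2d$ with $d\geq11$ odd, so that $N\geq4$. By \eqref{piece} only $\W_2$, of
dimension $N+1$, and $\W_4$, of dimension $N$, remain. If $\s$ acts nontrivially
on one of them, then that piece has a $B_3$-invariant subspace projectively
isomorphic to $\W$ or to its dual.

Take now $q=ie^{\pi i/d}$. Up to a sign independent of $n$, the $j$-th factor in
the product \eqref{norm} has the sign of
$\cos(2\pi n/d)+(-1)^j\cos(2\pi j/d)$. Thus $\W$ is definite. An invariant
Hermitian form on the subspace above is therefore definite or zero, and it is not
zero because $N>(N+1)/2$.

In $\W_2$, the index $n=d$ and the two odd indices with $|n-d/2|<2$ have one
sign, and the other indices have the opposite sign. So the signature is
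$(3,N-2)$, and there is no definite subspace of dimension $N$. In $\W_4$ the
indices $d$ and $d-2$ have opposite signs when $d\geq13$.

Finally let $d=11$. Up to scalars, the eigenvalues of $T_\alpha$ on $\W$ and on
$\W_4$ are the powers of a primitive $11$-th root of unity with exponents
$\{3,4,5,9\}$ and $\{3,4,5,0\}$. No map $u\mapsto c\pm u$ of $\Z/11$ takes the
first set to the second.
\end{proof}

\section{Johnson subgroups and proof of Theorem \ref{main}}

\subsection{Proof of Theorem \ref{main}}
Let $\g$ be the Lie algebra of the Zariski closure of the preimage of
$\rho_p(M_g)$ in $GL(V)$. It preserves each $V_\sigma$, because a subgroup of
finite index does. We first treat the generic levels.

\begin{proposition}\label{generic}
If $g\geq2$, $d\geq8$ and $r\notin\{18,30\}$, then $\g$ contains
$\bigoplus_\sigma\fsl(V_\sigma)$.
\end{proposition}

One further level needs a different starting point, given in Section
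\ref{fourteen}.

\begin{proposition}\label{exc}
The same conclusion holds for $g\geq2$ and $r=14$.
\end{proposition}

For $r=5$ and $r=7$ this conclusion is the theorem of Larsen and Wang \cite{LW}.
Together these cover all the levels in Theorem \ref{main}, which then follows
from the next lemma.

\begin{lemma}\label{johnson}
Let $g\geq2$. Modulo scalars, $\g$ is contained in
$\bigoplus_\sigma\fsl(V_\sigma)$. For every $k$, the Lie algebra of the Zariski
closure of $\rho_p(I_g(k))$ contains $[\g,\g]$.
\end{lemma}

\begin{proof}
The group $\rho_p(M_g)/\rho_p(I_g(1))$ is a quotient of $Sp(2g,\Z)$ in which
transvections have finite order. It is therefore finite, by Mennicke's theorem
\cite{Me}. The Torelli group is generated by separating twists and bounding pair
maps \cite{FM}. These act with order dividing $p$, so their determinants on each
$V_\sigma$ are $p$-th roots of unity. This gives the first claim. The second
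holds because $I_g(k)$ contains the $k$-th term of the lower central series of
$I_g(1)$, and $[\g,\g]$ is perfect.
\end{proof}

We prove Propositions \ref{generic} and \ref{exc} by induction on $g$. Until the
end of Section \ref{fourteen}, $r$ is as in one of these two propositions, and
when $g\geq3$ we assume the result in genus $g-1$.

\subsubsection{A spanning set}

\begin{lemma}\label{span}
The space $V$ is spanned by the subspaces $\Pi_0(\gamma)V$ with $\gamma$
nonseparating.
\end{lemma}

\begin{proof}
The orthogonal complement $U$ of their span is $M_g$-invariant. Suppose that
$U\neq0$. Consider all pants decompositions by nonseparating curves, and all
their basis vectors not orthogonal to $U$. Choose one such vector with the
smallest sum of colors. All its colors are positive.

Let $x$ be a curve carrying the largest color $m$. The two pants adjacent to $x$
are distinct, and they form a four-holed sphere $P$. Its boundary colors satisfy
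$1\leq a_i\leq m$, and $x$ separates $a_1,a_2$ from $a_3,a_4$. Fix the colors of
all curves other than $x$ and project $U$ to the resulting block of $P$. The
image is nonzero and $T_x$-invariant, so it contains an eigenvector $v$ of $T_x$.

By minimality, the colors of $x$ occurring in $v$ lie between $m$ and
$\min(a_1+a_2,a_3+a_4)$. By \eqref{mu}, no two of them differ by $2$. Their
number $\nu$ therefore satisfies
\[
4(\nu-1)\leq\min(a_1+a_2,a_3+a_4)-m,
\]
and some polynomial of degree $\nu$ in $Z_1(x)$ kills $v$.

Each component of the complement of $P$ is attached along at least two boundary
curves. So at most one of the three pairings of these four curves comes from
separating curves of $\Sigma_g$. Choose a nonseparating $y\subset P$ meeting $x$
twice. After relabeling, $y$ separates $a_1,a_3$ from $a_2,a_4$, and its smallest
admissible color is $a_1-a_3$.

Let $j$ be the smallest color of $y$ occurring in $v$. If $j-2\nu$ were
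admissible, then by (F2) no polynomial of degree $\nu$ in $Z_1(x)$ could kill
$v$. Hence
\[
j\leq a_1-a_3+2(\nu-1)\leq a_1-a_3+\tfrac12(a_3+a_4-m)<m .
\]
Replacing $x$ by $y$ lowers the sum of colors, which is a contradiction.
\end{proof}

\subsubsection{Curves of small color}
Let $V'=\bigoplus V'_\sigma$ be the space of the closed surface of genus $g-1$.

\begin{lemma}\label{ztwo}
The operators $Z_2(x)$, with $x$ nonseparating, generate the unital algebra
$\bigoplus_\sigma\End(V'_\sigma)$.
\end{lemma}

\begin{proof}
In genus one, $Z_2(\alpha)$ has simple spectrum on $V'_\sigma$, and
$Z_2(\alpha')$ is tridiagonal with nonzero entries next to the diagonal. So they
generate $\End(V'_\sigma)$. In higher genus, the algebra generated on $V'_\sigma$
is not scalar and is normalized by the stabilizer of $\sigma$. By induction it is
normalized by $SL(V'_\sigma)$, so it is $\End(V'_\sigma)$. Finally, for even $r$
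any eigenvalue of $Z_2(x)$ determines the parity $\sigma(x)$, so these modules
are pairwise non-isomorphic.
\end{proof}

Let $\gamma$ be a nonseparating curve, and let $a\geq0$ satisfy $a(a+1)<r$. If
$r$ is even, assume also $a\equiv\sigma(\gamma)\pmod2$. Let
$B_\sigma(\gamma,a)\subset V_\sigma$ be the subspace where $\gamma$ has color $a$
or $r-2-a$. For a handle $S\supset\gamma$ with boundary $\delta$, put
\[
L_\sigma(\gamma,a,S)=\Pi_0(\delta)B_\sigma(\gamma,a)=\ell_a\otimes V'_\sigma .
\]
Here $\ell_a\subset V(S;0)$ is a line, and $\sigma$ also denotes its restriction
to the complement of $S$. The \emph{small color} of $\gamma$ is $2$ if $r$ is
even and $\sigma(\gamma)=0$, and is $1$ otherwise. When $a$ is the small color we
drop it from the notation.

Cutting along $\gamma$ gives a closed surface $\Sigma'$ of genus $g-1$ with two
marked points. The projector $\Pi_a(\gamma)$ embeds $B_\sigma(\gamma,a)$ in the
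block of $\Sigma'$ with both points colored $a$. Handles containing $\gamma$
correspond to arcs joining the two points. We call two such handles
\emph{neighbors} if their arcs together form a nonseparating curve of $\Sigma'$.
Let $\A$ be the algebra generated by the boundary twists of all handles
containing $\gamma$. Let $\A_S\subset\A$ be generated by those of $S$ and its
neighbors.

On $B_\sigma(\gamma,a)$ the boundary $\delta'$ of any such handle has a color
$2t\leq2a$. The numbers $\mu_{2t}=e^{2\pi it(t+1)/r}$, $t\leq a$, are distinct.
So each $\Pi_{2t}(\delta')$ is a polynomial in $T_{\delta'}$ on this space. For
the small color, the eigenvalues of $T_{\delta'}$ lie in $\{1,e^{4\pi i/r}\}$,
or, with $r\geq14$, in $\{1,e^{4\pi i/r},e^{12\pi i/r}\}$. Either set lies in an
open half-plane bounded by a line through $0$, and has no relation
$\lambda^2=\lambda'\lambda''$ with $\lambda',\lambda''\neq\lambda$. This gives
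two facts.
\begin{itemize}
\item[(S1)] $\langle T_{\delta'}v,v\rangle\neq0$ for every nonzero $v$ on which
$\gamma$ has the small color.
\item[(S2)] If $T_{\delta'}$ acts as $t\otimes t'$ on an invariant space of such
vectors, then $t$ or $t'$ is a scalar.
\end{itemize}

\begin{lemma}\label{local}
Let $a\geq1$ and $S\supset\gamma$ be as above.
\begin{enumerate}
\item Let $\A_S$ act on the sum of the $B_\sigma(\gamma,a)$ over all $\sigma$
with a given restriction to $S$. Its image contains
$\End(L_\sigma(\gamma,a,S))$, extended by zero, for each such $\sigma$.
\item If $\delta'$ bounds a neighbor of $S$, then
$\Pi_0(\delta)\Pi_0(\delta')\Pi_0(\delta)$ has an eigenvalue in $(0,1)$ on
$L_\sigma(\gamma,S)$.
\item $\Pi_2(\delta)\,\A\,L_\sigma(\gamma,S)\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eta,\eta'$ be the arcs of $S$ and of a neighbor, and let
$x=\eta\cup\eta'$. Every nonseparating curve of the closed surface $\Sigma'$
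arises in this way. The projector $\Pi_0(\delta)$ is a cup and a cap along
$\eta$, divided by the value $\pm[a+1]$ of the unknot.

(1) Join the two strands colored $a$ by an edge colored $2$ running along
$\eta'$. This operator is supported in a disk around $\eta'$, so it is a linear
combination of the $\Pi_{2t}(\delta')$. Multiplying it on both sides by
$\Pi_0(\delta)$ produces the curve $x$ colored $2$, with a bubble colored
$(a,a)$. The bubble is a nonzero scalar. So $\A_S$ contains
$Z_2(x)\Pi_0(\delta)$, and Lemma \ref{ztwo} applies.

(2) The same picture shows that the operator is
$[a+1]^{-2}Z_a(x)^2\,\Pi_0(\delta)$. The small color $j$ of $x$ occurs in
$V'_\sigma$, and gives the eigenvalue
$\big([(a+1)(j+1)]/([a+1][j+1])\big)^2$. This lies in $(0,1)$ because
$(a+1)(j+1)<r$.

(3) An annulus around $x$ containing both marked points gives a block of a
four-holed sphere with colors $(a,a,j,j)$. Let $v_0$ be its basis vector of color
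$0$ on $\delta$. Let $x'$ be the core of the annulus passing between the two
points. The handles bounded by $T_{x'}^m\delta$ and $T_{x'}^{m+1}\delta$ are
neighbors. By the computation in (2), $\A v_0$ contains all the vectors
$T_{x'}^mv_0$. The twist $T_{x'}$ has simple spectrum on the block, and by (F2)
all coordinates of $v_0$ in its eigenbasis are nonzero. So these vectors span the
block, in which $\delta$ takes the color $2$.
\end{proof}

\subsubsection{Enlarging an ideal}
For a subspace $U$, we let $\fsl(U)$ act by zero on $U^\perp$.

\begin{lemma}\label{enlarge}
Let $U\subset V_\sigma$, $\dim U\geq2$, be such that $\fsl(U)$ is an ideal of the
image of $\g$ in $\End(V_\sigma)$.
\begin{enumerate}
\item For each nonseparating $\gamma$, the space $U\cap B_\sigma(\gamma)$ is an
$\A$-module.
\item If $U\cap L_\sigma(\gamma,S)\neq0$ for some pair $(\gamma,S)$, then
$U=V_\sigma$.
\end{enumerate}
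\end{lemma}

\begin{proof}
If $f\in M_g$ fixes $\sigma$, the simple ideals $\fsl(U)$ and $\fsl(fU)$ are
equal or commute. So $fU=U$ or $fU\perp U$. Now (1) follows from (S1).

Call $(\gamma,S)$ \emph{marked} if $U\cap L_\sigma(\gamma,S)\neq0$. By (1) and
Lemma \ref{local}(1), $U$ then contains $L_\sigma(\gamma,S)$. By Lemma
\ref{local}(2), $(\gamma,S')$ is marked for every neighbor $S'$. If $S_2$ is a
handle disjoint from $S$ and $\gamma_2\subset S_2$, then $L_\sigma(\gamma,S)$ and
$L_\sigma(\gamma_2,S_2)$ have a nonzero intersection, so $(\gamma_2,S_2)$ is
marked. Applying this twice shows that being marked depends only on the handle.

Let $S_0$ be a neighborhood of the first two curves in the chain of Humphries
generators \cite{FM}. Each generator and its inverse either preserve $S_0$ or
take it to a neighbor. Since $M_g$ is transitive on handles, induction on word
length shows that all handles are marked. In particular $fU$ meets $U$ whenever
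$f$ fixes $\sigma$, so $U$ is invariant under the stabilizer of $\sigma$.

Let $\gamma\subset S$, with $\sigma(\gamma)=0$ if $r$ is even. We claim that
$L_\sigma(\gamma,0,S)\subset U$. For odd $r$, apply (F5) with $u=r-2$ to
$L_\sigma(\gamma,S)$.

For even $r$, let $u$ be the least prime not dividing $r$. Then $u(u-1)<r$.
Indeed $r\geq14$ if $u=3$, $r\geq24$ if $u=5$, and $r\geq60$ if $u=7$. For
$u\geq11$ the product of the smaller primes exceeds $u^2$, by Bonse's inequality.
The space $L_\sigma(\gamma,u-1,S)$ meets $L_\sigma(\gamma_2,S_2)\subset U$, so it
lies in $U$ by Lemma \ref{local}(1). The mapping class of $S$ given by (F5) is
trivial modulo $2$, so it fixes $\sigma$. It takes this space to
$L_\sigma(\gamma,0,S)$, which proves the claim.

Color $0$ on $\gamma$ forces color $0$ on $\partial S$. So the projection of
$\Pi_0(\gamma)V$ to $V_\sigma$ lies in $L_\sigma(\gamma,0,S)$, or is zero when
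$\sigma(\gamma)=1$. Lemma \ref{span} now gives $U=V_\sigma$.
\end{proof}

\subsubsection{Proof of Proposition \ref{generic}}\label{pfgen}

\begin{lemma}\label{assoc}
Let $(W\otimes M)\oplus V_0$ be an orthogonal sum of Hermitian spaces, with
$\dim W\geq3$. Let $\mathfrak h$ be a Lie algebra of operators on it, stable
under adjoints and containing $\fsl(W)\otimes1$. Then there is an associative
algebra $\R\supset\End(W)\otimes1$, stable under adjoints and normalized by
$\mathfrak h$, with the following property. For each simple factor $\R_i$ of
$\R$, the Lie algebra $[\R_i,\R_i]$ is a simple ideal of $\mathfrak h$.
\end{lemma}

\begin{proof}
The $\fsl(W)$-modules $\fsl(W)$, $W$, $W^*$ and $\C$ are pairwise non-isomorphic.
Hence
\[
\mathfrak h=(\fsl(W)\otimes\mathsf A)\oplus(W\otimes\mathsf B)\oplus
(W^*\otimes\mathsf C)\oplus\mathfrak z,
\]
where $1\in\mathsf A\subset\End M$, $\mathsf B\subset\Hom(V_0,M)$,
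$\mathsf C\subset\Hom(M,V_0)$, and $\mathfrak z$ centralizes $\fsl(W)$. In terms
of a basis $w_i$ of $W$ and matrix units $E_{ij}$, we have
\begin{align*}
[E_{12}\otimes a,E_{23}\otimes a']&=E_{13}\otimes aa',&
[E_{12}\otimes a,w_2\otimes b]&=w_1\otimes ab,\\
[w_1^*\otimes c,E_{12}\otimes a]&=w_2^*\otimes ca,&
[w_1\otimes b,w_2^*\otimes c]&=E_{12}\otimes bc.
\end{align*}
So $\R=(\End W\otimes\mathsf A)\oplus(W\otimes\mathsf B)\oplus
(W^*\otimes\mathsf C)\oplus\mathsf{CB}$ is an associative algebra. It is
generated by the sum $\mathfrak m$ of the first three summands of $\mathfrak h$.
It is therefore normalized by $\mathfrak h$ and stable under adjoints, hence
semisimple. The space $\mathfrak m$ is also the sum of the nontrivial isotypic
components of $\R$. So the Lie algebra it generates is a Lie ideal of $\R$,
contained in $[\R,\R]$ and in $\mathfrak h$. As it generates the algebra $\R$, it
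equals $[\R,\R]$.
\end{proof}

Fix a handle $S$ with boundary $\delta$, and a nonseparating $\gamma\subset S$.
Let $\Theta$ be the set of $\sigma$ for which $S$ is good. Let $\g_\Theta$ be the
image of $\g$ acting on $V_\Theta=\bigoplus_{\sigma\in\Theta}V_\sigma$. The part
of $V_\Theta$ where $\delta$ has color $2$ has the form $\W\otimes M$. By
Proposition \ref{separate}, $\g_\Theta$ contains $\fsl(\W)\otimes1$, acting by
zero on the rest. Apply Lemma \ref{assoc}.

Put $B=\bigoplus_{\sigma\in\Theta}B_\sigma(\gamma)$. The projector $e$ onto
$\Pi_2(\delta)B$ lies in $\End(\W)\otimes1$ and has rank one on $\W$. Write
$e=\sum e_i$ with $e_i\in\R_i$. Each $e_i$ is an orthogonal projector. It is not
the unit of $\R_i$, because $e$ is conjugate in $\R$ to a projector orthogonal to
it. Fix $\sigma\in\Theta$. By Lemma \ref{local}(3) there is an index $i$ with
$e_i\A L_\sigma(\gamma,S)\neq0$. Taking adjoints and using Lemma \ref{local}(1),
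we get
\begin{equation}\label{contains}
\A\cdot\operatorname{Im}e_i\supset L_\sigma(\gamma,S).
\end{equation}

Let $f=T_{\delta'}$ be the boundary twist of any handle containing $\gamma$. We
claim that $f$ normalizes $\R_i$. Otherwise $f\R_if^{-1}$ commutes with $\R_i$,
because these algebras are generated by distinct simple ideals of $\g_\Theta$.
Then $fe_if^{-1}$ commutes with $e_i$ and has the same rank. By (S1), no nonzero
vector of its image is orthogonal to $\operatorname{Im}e_i$. So it equals $e_i$.
Thus $e_i$ is central in $\R_i$, which is a contradiction.

Write the support of $\R_i$ as $U\otimes U'$, with $\R_i=\End(U)\otimes1$. Each
twist $f$ as above acts on it as $t\otimes t'$. Hence
$\A\cdot\operatorname{Im}e_i=U_1\otimes U'$ for some $U_1\subset U$, and this
space lies in $B$.

For $f=T_\delta$ the factor $t'$ is a scalar, because $T_\delta$ is a scalar on
$\operatorname{Im}e_i$. If $\delta'$ bounds a neighbor of $S$, then by
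\eqref{contains} and Lemma \ref{local}(2) the twists $T_{\delta'}$ and $T_\delta$
do not commute on $U_1\otimes U'$. So the factor $t$ of $T_{\delta'}$ is not a
scalar on $U_1$, and by (S2) its factor $t'$ is a scalar. Thus $\A_S$ acts on
$U_1\otimes U'$ through $U_1$ alone. By \eqref{contains} and Lemma
\ref{local}(1), some element of $\A_S$ has rank one there. Therefore
$\dim U'=1$.

We have shown that $\fsl(U)$ is an ideal of $\g_\Theta$ and that
$U\supset L_\sigma(\gamma,S)$. Since $\fsl(U)$ preserves $V_\sigma$, we have
$U\subset V_\sigma$. Lemma \ref{enlarge} gives $U=V_\sigma$, so
\begin{equation}\label{theta}
\g_\Theta\supset\bigoplus_{\sigma\in\Theta}\fsl(V_\sigma).
\end{equation}
This finishes the proof for odd $r$.

Let $r$ be even. Every $\sigma$ has a good handle, so exactly one simple ideal
$\s_\sigma$ of $\g$ acts nontrivially on $V_\sigma$, and it acts as
$\fsl(V_\sigma)$. It remains to show that these ideals are distinct.

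Suppose that $d$ is odd. The equivalence relation $\s_\sigma=\s_{\sigma'}$ is
invariant under $Sp(2g,\Z/2)$, which acts primitively on the nonzero classes. The
set $\Theta$ contains $0$ and at least two nonzero classes, and by \eqref{theta}
these are inequivalent. So all classes are inequivalent.

Suppose that $d$ is even and $\sigma\neq\sigma'$. After exchanging them, there is
a curve $x$ with $\sigma(x)=1$ and $\sigma'(x)=0$. Since $g\geq2$, the curve $x$
lies in a handle which is good for $\sigma$, and this handle is not good for
$\sigma'$. By Proposition \ref{separate}, its algebra $\s$ acts nontrivially on
$V_\sigma$ and by zero on $V_{\sigma'}$. So $\s_\sigma\neq\s_{\sigma'}$.\qed

\subsection{Proof of Proposition \ref{exc}}\label{fourteen}
For $r=14$ the space $\W$ has dimension $2$, and we replace it by the
five-dimensional block $W$ of a four-holed sphere with colors $(4,4,4,4)$.

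The group $B_3$ acts on $W$. Up to a scalar, a half twist has eigenvalues
$(-1)^tq^{t(t+1)}$, $0\leq t\leq4$. These are the powers of $e^{2\pi i/14}$ with
exponents $0,8,3,13,10$. They are distinct, so $W$ is irreducible by (F2). The
norms of the basis vectors have the signs of the $[2t+1]$, and these signs differ
for $q=e^{3\pi i/14}$. So the projective image is infinite.

Since $5$ is prime, the Lie algebra of the closure either acts irreducibly, or
has five weight lines permuted transitively by $B_3$. A cycle of length $m$ on
these lines would put a coset of the $m$-th roots of unity in the spectrum of a
half twist. The only such coset with $m>1$ has exponents $\{3,10\}$. So the two
generators would act by transpositions at most, and could not be transitive.
Hence the Lie algebra acts irreducibly, and modulo scalars it is $\fsl_2$,
$\mathfrak{so}_5$ or $\fsl_5$. The first two preserve a unique bilinear form up
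to scale. This would make the set of exponents invariant under some map
$u\mapsto c-u$ of $\Z/14$, which it is not. So the Lie algebra is $\fsl(W)$.

Take a handle $S\supset\gamma$ with boundary $\delta$, and a nonseparating curve
$x$ disjoint from $S$. Let $P$ be the four-holed sphere from the proof of Lemma
\ref{local}(3). It is bounded by two copies of $\gamma$, by $x$ and by a curve
$x''$ homologous to $x$, and it contains $\delta$ and $x'$. Let $\Theta$ now be
the set of $\sigma$ vanishing on $S$ and on $x$. Every $\sigma$ belongs to a set
of this form.

The blocks of $P$ which occur in $V_\Theta$ have even colors $(a,a,b,c)$. Let
$\s$ be the simple ideal of the Lie algebra of $\langle T_\delta,T_{x'}\rangle$
which acts as $\fsl(W)$ on $W$. If $a=6$, then by \eqref{piece} only the colors
$0,4,8,12$ of $\delta$ occur in $V_\Theta$, so $\s$ acts by zero. If $a\neq6$, a
block of dimension at least $5$ has dimension $5$, with $a\in\{4,8\}$ and
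$b=c\in\{4,6,8\}$. For $b=6$ the twist $T_{x'}$ has three distinct eigenvalues,
whereas it has four on $W$, so again $\s$ acts by zero. The four remaining blocks
are identified with $W$ by the operators of (F4), which commute with $\g$. Hence
$\s$ acts on $V_\Theta$ as $\fsl(W)\otimes1$, and Lemma \ref{assoc} applies.

Let $g\geq3$. The algebra $\R$ contains the projector onto the part of
$\bigoplus_{\sigma\in\Theta}\ell_4\otimes V'_\sigma$ where $x$ has color $4$ or
$8$. Here $\ell_4\subset V(S;0)$ is the line of color $4$ or $8$ on $\gamma$. The
Lie algebra of the mapping classes supported outside $S$ normalizes $\R$. By
induction, its action on this sum contains each $\fsl(V'_\sigma)$. So $\R$
contains each $\fsl(\ell_4\otimes V'_\sigma)$, and one of its simple factors is
$\End(U)$ with $\ell_4\otimes V'_\sigma\subset U\subset V_\sigma$. This space
meets $L_\sigma(\gamma_2,S_2)$ for a handle $S_2$ disjoint from $S$. Lemma
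\ref{enlarge} gives \eqref{theta}, and we conclude as in Section \ref{pfgen}.

Let $g=2$ and $\sigma\in\Theta$. Then $V_\sigma$ contains exactly one copy of
$W$. Lemma \ref{assoc}, applied to $V_\sigma$, gives an ideal $\fsl(U)$ with
$U\supset W$. So $U$ contains the basis vector $v\in W$ of color $2$ on $x'$,
which lies in $B_\sigma(x')$. Let $\delta^*$ be a separating curve disjoint from
$x$ and $x'$ and meeting $\gamma$ twice. By (F2), $\Pi_0(\delta^*)v\neq0$. The
two parts of Lemma \ref{enlarge} now give $U=V_\sigma$.

To see that the ideals $\s_\sigma$ are distinct in genus two, we count
dimensions. For $t=0,\dots,6$, the good piece of $V(S;2t)$ has dimension
$4,2,3,1,2,0,1$, and each other piece has dimension $3,3,2,2,1,1,0$. So
$\dim V_\sigma$ is $35$ for $\sigma=0$ and $28$ otherwise. The eigenvalues of
$T_\delta$ on $V_\sigma$ have multiplicities $12,6,8,2$ if $\sigma$ vanishes on
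exactly one side of $\delta$, and $9,10,5,4$ if it vanishes on neither side. Two
such classes have different ideals, and primitivity finishes the proof.\qed

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary \ref{free}]
A dense subgroup of a connected semisimple real Lie group contains a dense free
subgroup of rank two \cite{BG}. Applying this to the unitary Galois conjugate
gives the second assertion. The values $p=32,48,72,120$, and $p=40$ with
$g\geq3$, are covered by \cite{FK}.

There remains $g=2$, $p=40$, where $r=10$. Consider the three-dimensional block
$(2,2,2,2)$ of a four-holed sphere. The eigenvalues of a half twist are the
powers of $e^{2\pi i/10}$ with exponents $0,6,3$, and the form is indefinite for
$q=e^{3\pi i/10}$. As in Section \ref{fourteen}, the Lie algebra acts irreducibly
on this block, so $[\g,\g]\neq0$. By Lemma \ref{johnson} the group
$\rho_p(I_2(k))$ is not virtually solvable, and the Tits alternative \cite{Ti}
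applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{irr}]
The $V_\sigma$ are pairwise non-isomorphic irreducible modules over
$\prod_\sigma SL(V_\sigma)$. By Theorem \ref{main}, the irreducible summands of
$\rho_p$ therefore correspond to the orbits of $M_g$ on the indices $\sigma$.
There is one orbit for odd $p$. For $8\mid p$ there are two: the zero and the
nonzero classes, or the even and the odd spin structures. The two nonzero
summands of \cite{AF} must then be these irreducible ones.
\end{proof}

\end{document}
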